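# Superquadratic formula lower bounds for majority

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that De Morgan formulas for the majority of $n$ bits have size $\Omega(n^2\log^c n)$ for an absolute constant $c>0$, and that monotone formulas for majority have size $\Omega(n^{5/2})$. The previous lower bounds in both models were quadratic. The first bound holds for every symmetric function that is not 2-periodic near the middle of the cube.

## 1. Introduction

A *De Morgan formula* is a binary tree of AND and OR gates with literals at the leaves. Its size is its number of leaves. It is *monotone* if no literal is negated. We write $L(f)$ and $L_+(f)$ for the minimum size of a De Morgan formula and of a monotone formula for $f$. Constants have size zero. Let $\mathrm{MAJ}_n(x)=1$ if and only if $|x|>n/2$.

### Previous results

Khrapchenko [Khr] proved $L(\mathrm{MAJ}_{2l+1})\ge(l+1)^2$ in 1971. Ueno [Uen] improved this to $(l+1)^2+1$ by adding clique constraints to the linear programming bound of Karchmer, Kushilevitz and Nisan [KKN]. For monotone formulas, Radhakrishnan [Rad] proved the bound $\lfloor k/2\rfloor\, n\log\frac n{k-1}$ for threshold $k$, which has order $n^2$ for majority. Boppana's stronger bounds [Bop] concern read-once amplification and do not apply to general monotone formulas. Known upper bounds are $L(\mathrm{MAJ}_n)=O(n^{3.91})$ [Ser] and $L_+(\mathrm{MAJ}_n)=O(n^{5.3})$ [Val].

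To my knowledge, no $\omega(n^2)$ lower bound was known for any symmetric function in either model. The bound of [KKN] cannot exceed $4n^2$, and the adversary bounds [LLS, HLS] cannot exceed $n^2$. Shrinkage [Hås2, Tal1] gives nearly cubic bounds for Andreev's function, but only $\Omega(n^2)$ for majority.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that
$$L(\mathrm{MAJ}_n)=\Omega(n^2\log^c n).$$
More generally, suppose a symmetric function $f$ of $n$ variables takes different values at weights $w-1$ and $w+1$. Then $L(f)=\Omega(m^2\log^c m)$, where $m=\min(w,n-w)$.

**Theorem 2.** $L_+(\mathrm{MAJ}_n)=\Omega(n^{5/2})$.

Theorem 1 also covers counting modulo any fixed $q\ge3$. The constant $c$ is effective but small, and I have not computed it.

The main step toward Theorem 1 is a new shrinkage theorem. Let $L_\oplus(f)$ be the minimum size of a formula whose leaves may be arbitrary parities or negated parities. A random restriction $\rho\sim\mathcal R_p$ leaves each variable free with probability $p$ and otherwise fixes it to a uniform bit, independently.

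**Theorem 3.** There is an absolute constant $\lambda>0$ with the following property. If $f$ has a De Morgan formula of sufficiently large size $S$, then for some $p\in[S^{-1/8},1]$,
$$\mathbb E_{\rho\sim\mathcal R_p}\,L_\oplus(f_\rho)=O\!\left(\frac{p^2S}{\log^\lambda S}\right).$$

Parity shows that the factor $p^2$ in ordinary shrinkage is optimal. Theorem 3 says that one can beat this factor once parities are allowed as leaves.

To prove it, we introduce a subadditive measure based on second differences (Section 3). Gates at which subadditivity is tight keep us within a class of functions of boundedly many parities (Section 4). Every formula has a range of scales where subadditivity is nearly tight. A restriction tuned to that range therefore turns most subformulas there into functions of a few parities (Section 6). Finally, majority remains hard with parity leaves (Section 7).

The theme that small formulas have affine restrictions appears in the $\Omega(n\log n)$ bound of Fischer, Meyer and Paterson [FMP] over the full binary basis.

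Theorem 2 has a separate elementary proof, given in Section 2.

### Notation

Logarithms are binary, and all implicit constants are absolute. The point $x^i$ is $x$ with bit $i$ flipped, and $x^{ij}=(x^i)^j$, so $x^{ii}=x$. The sensitivity $s_f(x)$ is the number of $i$ with $f(x^i)\ne f(x)$. A *square* is a two-dimensional face of the cube.

At a gate $g\wedge h$, the *state* of $x$ is $(g(x),h(x))$. We abbreviate
$$\mathsf 0=(0,0),\qquad \mathsf a=(1,0),\qquad \mathsf b=(0,1),\qquad \mathsf 1=(1,1).$$
At a gate $g\vee h$, we use the states of $\neg g\wedge\neg h$.

## 2. Monotone formulas

Put $\kappa=(128/125)^{1/3}>1$. Let $\nu$ be a positive function on the cube such that $\nu(x)\le\kappa\nu(y)$ whenever $x$ and $y$ are at distance at most two. Define
$$\Psi(f)=\sum_x\nu(x)\,s_f(x)^{5/2}.$$

**Lemma 4.** If $g$ and $h$ are monotone, then $\Psi(g\wedge h)$ and $\Psi(g\vee h)$ are at most $\Psi(g)+\Psi(h)$.

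*Proof.* Negating all inputs and outputs exchanges AND with OR and preserves the hypotheses, so consider $g\wedge h$. Put
$$D=s_g^{5/2}+s_h^{5/2}-s_{g\wedge h}^{5/2}.$$
We must show that $\sum_x\nu(x)D(x)\ge0$.

Call a square *full* if all four states occur on it. By monotonicity, its top has state $\mathsf 1$ and its bottom has state $\mathsf 0$. We distribute $D$ among the full squares.

*State $\mathsf 1$.* Suppose $x$ has $\alpha,\beta,\omega$ lower neighbours in states $\mathsf b,\mathsf a,\mathsf 0$ respectively. Put $A=s_g(x)=\alpha+\omega$, $B=s_h(x)=\beta+\omega$, and $M=(A+B)/2$. By concavity of the square root,
$$-D(x)=(\alpha+\beta+\omega)^{5/2}-A^{5/2}-B^{5/2}
\le\frac{15}4\int_0^\alpha\!\!\int_0^\beta\sqrt{\omega+s+t}\,dt\,ds
\le\frac{15}4\alpha\beta\sqrt M.$$
The point $x$ lies in exactly $\alpha\beta$ full squares. Charge $\frac{15}4\sqrt M$ to each.

*State $\mathsf 0$.* Suppose $x$ has $\gamma,\delta,\omega'$ upper neighbours in states $\mathsf a,\mathsf b,\mathsf 1$ respectively. Then
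$$D(x)=(\gamma+\omega')^{5/2}+(\delta+\omega')^{5/2}-\omega'^{\,5/2}\ge\gamma^{5/2}+\delta^{5/2}.$$
Divide this amount equally among the $\gamma\delta$ full squares containing $x$.

*State $\mathsf a$.* Here $s_{g\wedge h}(x)=s_h(x)$, so $D(x)=s_g(x)^{5/2}$. Exactly $s_g(x)$ edges lead down from $x$ to state $\mathsf 0$. Give $s_g(x)^{3/2}$ to each such edge, and divide that equally among the full squares containing the edge. Treat state $\mathsf b$ symmetrically.

Any nonnegative amount with no square to receive it is discarded.

Now fix a full square, with parameters $A,B,M$ at its top and $\gamma,\delta$ at its bottom. Its $\mathsf 0\mathsf a$ edge lies in exactly $\delta$ full squares. Its $\mathsf a$ corner has $g=1$ and lies below the top, so by monotonicity it has $s_g\ge A$. The symmetric statements hold for $\mathsf b$. The square therefore receives at least
$$\frac{A^{3/2}}\delta+\frac{B^{3/2}}\gamma+\frac{\gamma^{5/2}+\delta^{5/2}}{\gamma\delta}.$$

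Put $R=\sqrt{(\gamma^2+\delta^2)/2}$. Hölder's inequality gives
$$A+B\le\left(\frac{A^{3/2}}\delta+\frac{B^{3/2}}\gamma\right)^{2/3}(\delta^2+\gamma^2)^{1/3},$$
so the first two terms sum to at least $2M^{3/2}/R$. The third is at least $2\sqrt R$, because $\gamma^{5/2}+\delta^{5/2}\ge2R^{5/2}$ and $\gamma\delta\le R^2$. By the AM–GM inequality,
$$\frac{2M^{3/2}}R+\sqrt R+\sqrt R\ge3\cdot2^{1/3}\sqrt M=\kappa\cdot\frac{15}4\sqrt M.$$

Each full square thus receives at least $\kappa$ times its charge. The weight $\nu$ of its top is at most $\kappa$ times the weight of any other corner, so its weighted balance is nonnegative. ∎

**Proof of Theorem 2.** By fixing one variable if necessary, assume $n=2l+1$. Take $\nu(x)=\kappa^{-||x|-l|/2}$. For a single variable,
$$\Psi(x_i)=\sum_x\nu(x)\le\binom nl\sum_{j\in\mathbb Z}\kappa^{-|j|/2}=O\!\left(\binom nl\right).$$
The points of weight $l$ give $\Psi(\mathrm{MAJ}_n)\ge\binom nl(l+1)^{5/2}$. By Lemma 4, $\Psi(\mathrm{MAJ}_n)\le L_+(\mathrm{MAJ}_n)\,\Psi(x_1)$. ∎

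Taking $\nu$ constant also gives $\mathbb E_x\,s_f(x)^{5/2}\le L_+(f)$ for every monotone $f$.

## 3. A measure based on second differences

From now on, functions need not be monotone, and $x$ is uniform on the cube. Define
$$\Delta_{ij}f(x)=f(x)+f(x^{ij})-f(x^i)-f(x^j),$$
$$\Phi(f)=\sum_{i,j}\mathbb E_x|\Delta_{ij}f(x)|,\qquad
\Phi^\circ(f)=\sum_{i\ne j}\mathbb E_x|\Delta_{ij}f(x)|.$$
Then $\Phi=\Phi^\circ+2I$, where $I(f)=\mathbb E_xs_f(x)$. A literal has $\Phi=2$.

If distinct $i,j$ are both sensitive at $x$, then $|\Delta_{ij}f(x)|\ge1$. Hence $I^2\le\mathbb E s_f^2\le\Phi^\circ+I$, and so
$$\Phi\le\Phi^\circ+2+2\sqrt{\Phi^\circ}.\tag{1}$$
For $\rho\sim\mathcal R_p$ we have $\mathbb E\,I(f_\rho)=pI(f)$ and
$$\mathbb E\,\Phi^\circ(f_\rho)=p^2\Phi^\circ(f),\qquad \mathbb E\,\Phi(f_\rho)\ge p^2\Phi(f).\tag{2}$$

Let $v$ be a gate with inputs $g,h$. Its *slack* is $\varepsilon_v=\Phi(g)+\Phi(h)-\Phi(v)$. We consider two kinds of defect.

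* A *jump* is a pair $(x,i)$ such that both $g$ and $h$ differ between $x$ and $x^i$.
* A *pinch* is a triple $(x,i,j)$, with $i\ne j$, such that $x$ and $x^{ij}$ have state $\mathsf 0$, while $x^i$ and $x^j$ have different states.

Let $J_v$ and $P_v$ be the numbers of jumps and pinches, each divided by $2^n$. The gate is *clean* if $J_v=P_v=0$. Under $\mathcal R_p$, the expected values of these two quantities are $pJ_v$ and $p^2P_v$.

**Lemma 5.** Every gate satisfies $\varepsilon_v\ge\max(P_v,J_v^2)$. In particular, $\Phi$ is subadditive and $\Phi(f)\le2L(f)$.

*Proof.* Since $\Phi$ is invariant under negation, assume $v=g\wedge h$. Put $\xi=g-h$. For an unordered pair $X$ of states:

* let $G(X),H(X),V(X)$ be the sums of $g,h,gh$ over the pair;
* let $z(X)$ be its number of $\mathsf 0$'s;
* let $\pi(X)$ be the product of its two values of $\xi$.

Define
$$\sigma(X,Y)=|G(X)-G(Y)|+|H(X)-H(Y)|-|V(X)-V(Y)|-z(X)\pi(Y)-z(Y)\pi(X).$$
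This function is symmetric and has the following values.

| | 00 | 0a | 0b | 01 | aa | bb | ab | a1 | b1 | 11 |
|---|---|---|---|---|---|---|---|---|---|---|
| **00** | 0 | 1 | 1 | 1 | 0 | 0 | 4 | 2 | 2 | 2 |
| **0a** | | 0 | 2 | 0 | 0 | 2 | 2 | 1 | 1 | 1 |
| **0b** | | | 0 | 0 | 2 | 0 | 2 | 1 | 1 | 1 |
| **01** | | | | 0 | 0 | 0 | 0 | 1 | 1 | 1 |
| **aa** | | | | | 0 | 4 | 2 | 0 | 2 | 0 |
| **bb** | | | | | | 0 | 2 | 2 | 0 | 0 |
| **ab** | | | | | | | 0 | 0 | 0 | 0 |
| **a1** | | | | | | | | 0 | 2 | 0 |
| **b1** | | | | | | | | | 0 | 0 |
| **11** | | | | | | | | | | 0 |

Given $(x,i,j)$, let $X$ be the states of $x,x^{ij}$ and let $Y$ be the states of $x^i,x^j$. Then $z(X)\pi(Y)+z(Y)\pi(X)$ is a sum of four terms, one for each corner. By translation invariance, each has the same expectation as $\mathbf 1[x\text{ has state }\mathsf 0]\,\xi(x^i)\xi(x^j)$. This also holds for $i=j$. Therefore
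$$\varepsilon_v=\sum_{i,j}\mathbb E_x\,\sigma(X,Y)+4\,\mathbb E_x\left[\mathbf 1[x\text{ has state }\mathsf 0]\Big(\sum_i\xi(x^i)\Big)^2\right].$$

All table entries are nonnegative. The first row shows that $\sigma\ge1$ on a pinch, so $\varepsilon_v\ge P_v$.

Suppose $(x,i)$ and $(x,j)$ are both jumps. Then $Y$ consists of two copies of the state complementary to that of $x$. The table gives $\sigma\ge1$ in all sixteen such cases. Thus $\varepsilon_v$ is at least the mean square of the number of jumps at $x$, which is at least $J_v^2$. ∎

## 4. Clean gates and tame functions

Up to symmetries of the cube and negation of the output, there are fourteen Boolean functions of three variables. We call eight of the classes *allowed*:
$$0,\quad x,\quad x\wedge y,\quad x\wedge(y\vee z),\quad \mathrm{MAJ}_3,\qquad x\oplus y,\quad x\oplus y\oplus z,\quad (x\oplus y)\wedge z.$$
The other six are *forbidden*. They are represented by the indicators of these sets.

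| Set | Points | Shape |
|---|---|---|
| $X_1$ | 000 | one point |
| $X_2$ | 000, 111 | antipodal pair |
| $X_3$ | 000, 011, 111 | edge and isolated point |
| $X_4$ | 100, 010, 001 | three isolated points |
| $X_5$ | 100, 101, 001, 011 | path on four points |
| $X_6$ | 000, 110, 111, 101 | path on three points and isolated point |

As a check, the allowed classes have sizes $2,6,24,48,8,6,2,24$, and the forbidden classes have sizes $16,8,48,16,24,24$. These sum to $256$.

A function is *tame* if its restriction to every three-dimensional face is allowed. Tameness is preserved by negation and by restriction. Every function depending on at most two variables is tame.

**Lemma 6.** A clean gate with tame inputs has a tame output.

*Proof.* Assume the gate is $g\wedge h$. Suppose that on some 3-face its zero set $Z$ is forbidden. On this face the zero sets $Z_g,Z_h$ are allowed and have union $Z$, so both are nonempty proper subsets of $Z$. As there are no jumps, $\mathsf 0$ is never adjacent to $\mathsf 1$, and $\mathsf a$ is never adjacent to $\mathsf b$.

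Up to symmetry, $Z$ is one of $X_1,\dots,X_6$ or the complement of one of $X_1,\dots,X_4$.

*Case 1: $Z$ is some $X_i$, or the complement of $X_2$ or $X_3$.* These two complements are a six-cycle and a path. In every subcase, each point of $Z$ has a neighbour outside $Z$, so state $\mathsf 0$ does not occur. Hence $Z_g,Z_h$ partition $Z$ into unions of connected components. But either $Z$ is connected, or every such partition has a one-point part. A one-point set is forbidden, so both alternatives are impossible.

*Case 2: $Z=\{000,110,101,011,111\}$.* Only $111$ can have state $\mathsf 0$. Assume $000\in Z_g$. If $Z_g$ contains a point of weight two, that point has state $\mathsf b$, which forces $111\in Z_g$. Thus $Z_g$ has type $X_1$, $X_2$, $X_3$ or $X_6$, a contradiction.

*Case 3: $Z$ contains every point except $111$.* The points of weight two have state $\mathsf a$ or $\mathsf b$. Both states occur somewhere on the face, since $Z_g,Z_h\ne Z$.

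Suppose the three points of weight two have the same state, say $\mathsf a$. Then $000$ must have state $\mathsf b$, and the points of weight one must have state $\mathsf 0$. This gives a pinch.

Otherwise, by symmetry, $110$ has state $\mathsf b$ and $101,011$ have state $\mathsf a$. Then $100$ and $010$ have state $\mathsf 0$. As there are no pinches, $000$ has state $\mathsf b$, and therefore $001$ has state $\mathsf 0$. Now the square $\{000,100,001,101\}$ gives a pinch. ∎

**Lemma 7.** There is an absolute constant $r_0$ such that every tame function is a function of at most $r_0$ parities on disjoint sets of variables.

*Proof.* Let $f$ be tame and fix $i\ne j$. For an assignment $y$ to the other variables, let $f_y$ be the resulting function of $x_i,x_j$. Call $y$ *alternating* if $f_y$ is XOR or its negation, *constant* if $f_y$ is constant, and *skew* otherwise. We claim that alternating and skew assignments cannot both exist.

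Suppose they do, and choose an alternating $y$ and a skew $y'$ at minimum distance $d$. In an allowed function, the square opposite an alternating square is alternating or constant. Hence $d\ge2$. By minimality, every assignment strictly between $y$ and $y'$ is constant.

Let $k,l$ be two coordinates where $y$ and $y'$ differ. Suppose $f_{y^k}$ and $f_{y^l}$ are the same constant $e$. Take any edge $uu'$ of $\{0,1\}^2$, named so that $f_y(u)\ne e$, and consider the 3-face spanned by this edge and the directions $k,l$. The set where $f\ne e$ consists of $(u,y)$ and a subset of $\{(u,y^{kl}),(u',y^{kl})\}$. To avoid $X_1,X_2,X_3$, that subset must be $\{(u,y^{kl})\}$. Thus $f_{y^{kl}}=f_y$. This is impossible, because $y^{kl}$ is constant or skew.

It follows that $d=2$ and, say, $f_{y^k}=0$ and $f_{y^l}=1$. If $f_{y'}$ had exactly one 1 or exactly one 0, it would form $X_1$ with one of these two constant squares. So $f_{y'}$ is a literal, say in $x_i$. Fix $x_j$ so that $f_y=\neg f_{y'}$, and let $u$ be the value of $x_i$ for which $f_y=1$. On the face with directions $i,k,l$, the ones of $f$ are
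$$(u,y),\quad (u,y^l),\quad (1-u,y^l),\quad (1-u,y').$$
They form $X_5$. This contradiction proves the claim.

Write $i\sim j$ if $f(x^{ij})=f(x)$ for all $x$. This is an equivalence relation, and $f$ is a function $f^*$ of the parities of its classes. By the claim, an alternating square in directions $i,j$ implies $i\sim j$.

The function $f^*$ is a restriction of $f$ to one representative of each class. It is therefore tame and has no alternating square. Its 3-faces belong to the first five allowed classes, all of which have sensitivity at most two. Hence $f^*$ has sensitivity at most two. By Simon's theorem [Sim], a function of maximum sensitivity $s$ depends on $2^{O(s)}$ variables. ∎

**Corollary 8.** There are absolute constants $k_0\ge3$ and $c_0>0$ such that:

1. A tame function has $L_\oplus=O(1)$.
2. A tame function depending on $k\ge k_0$ variables has $\Phi^\circ\ge c_0k^2$.
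3. If a gate has tame inputs and is not clean, then $J_v+P_v\ge c_0$.

*Proof.* Part 1 is immediate. For part 2, some relevant parity contains at least $k/r_0$ variables. Distinct $i,j$ in it satisfy $\mathbb E|\Delta_{ij}f|=2\Pr[f(x)\ne f(x^i)]\ge2^{-r_0}$. For part 3, fix the directions of a defect. Whether the defect occurs at $x$ depends on at most $2r_0$ linear forms in $x$, so it occurs with probability at least $4^{-r_0}$. ∎

## 5. Standard tools

We use the following published results, together with basic Fourier analysis [OD].

**(A)** [Rei, BBCMW] A function with a De Morgan formula of size $S$ can be approximated pointwise within $\delta\le1/3$ by a real polynomial of degree $O(\sqrt S\log(1/\delta))$ that takes values in $[0,1]$ on the cube.

**(B)** [She] Let $Q_0:\{0,1\}^N\to[-1,1]$ have degree $d$, and let $\delta>0$. There is a polynomial $Q$ of degree $O(d+\log(1/\delta))$ with $|Q(y+e)-Q_0(y)|\le\delta$ for all $y\in\{0,1\}^N$ and $e\in[-1/3,1/3]^N$.

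**(C)** [Pat] Let $N$ be odd. A symmetric function of $N$ bits that differs at weights $(N-1)/2$ and $(N+1)/2$ needs degree $\Omega(N)$ for pointwise approximation within $1/3$.

**(D)** [NS] A Boolean function of real degree $d$ depends on at most $d2^{d-1}$ variables.

**(E)** Let $h_1,h_2,\dots$ be a finite list of functions, each depending on at most $k$ variables. Let $\tau(x)$ be the first index $j$ with $h_j(x)=1$, or $\infty$ if there is none. For $q<1/9$ and $\rho\sim\mathcal R_q$, the decision-tree depth of $\tau_\rho$ is at least $d$ with probability at most $(9qk)^d$.

Statement (E) is Håstad's switching lemma [Hås1] in the form of [Tha, Lemma 1]. Apply that lemma to the concatenation of DNFs for the $h_j$. Its canonical decision tree finds the first satisfied term, and so determines $\tau$.

Call a Boolean function of such a $\tau$ a *$k$-list*. A decision tree of depth $d$ has formula size $O(2^d)$. So every $k$-list $u$ satisfies
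$$\mathbb E_{\rho\sim\mathcal R_{1/(36k)}}L(u_\rho)=O(1),\qquad \Phi(u)=O(k^2).\tag{3}$$
The second bound follows from the first by (2) and Lemma 5.

### Decomposing a formula

The following is a version of the decomposition used in [IMZ, Tal1]. Write $|v|$ for the size of the subformula at $v$. Let $F$ have size $S$, and let $1\le t<S$. A *$t$-piece* is a maximal subformula of size at most $t$.

Among the gates of size greater than $t$, at most $S/t$ have two pieces as children, and fewer than $S/t$ have none. Each remaining gate has exactly one piece as a child, called its *side input*. These remaining gates form at most $2S/t$ paths, called *chains*. A *run* is a contiguous part of a chain.

A side input *fires* if it is 0 at an AND gate or 1 at an OR gate. The output of a run is determined by its topmost firing side input. If none fires, the output equals the bottom input $y$. The run therefore computes $u_0\vee(u_1\wedge y)$, where $u_e$ is its output for $y=e$.

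**Lemma 9.**

1. Suppose $N$ of the $t$-pieces are marked. Then $F$ is equivalent to an AND/OR tree whose leaves are the marked pieces, each used once, and $O(N+S/t)$ other functions, called *blocks*. If a restriction makes every unmarked piece depend on at most $k$ variables, it makes every block a $k$-list.
2. $F$ is equivalent to an AND/OR tree with $O(S/t)$ leaves, each a function of formula size at most $t$. The same holds for formulas with parity leaves.

*Proof.* For part 1, replace each maximal run with unmarked side inputs by $u_0\vee(u_1\wedge y)$. The blocks are these functions $u_0,u_1$ and the unmarked pieces that are not side inputs. For part 2, cut the chains greedily into runs whose side inputs have total size at most $t$, and make the same replacement. Two consecutive runs have total side size greater than $t$, so there are $O(S/t)$ runs. ∎

The next lemma follows Tal's proof of shrinkage [Tal1].

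**Lemma 10.** Let $L(g)\le S$ and $\rho\sim\mathcal R_p$.

1. For $j\in\{2,3\}$, the probability that $g_\rho$ depends on at least $j$ variables is $O((p^2S)^{j/2})$.
2. $\mathbb E\big[L_\oplus(g_\rho)^2\,\mathbf 1[\deg g_\rho\ge2]\big]=O(p^2S+p^4S^2)$.

*Proof.* Regard $g$ as $\pm1$-valued. By (A), its Fourier weight above level $k$ is $O(e^{-\Omega(k/\sqrt S)})$. For $d\ge1$, the expected weight of $g_\rho$ at level $d$ is therefore at most
$$p^d\sum_T\widehat g(T)^2\binom{|T|}d\le\big(O(p\sqrt S)\big)^d.$$
The Fourier coefficients of a Boolean function of degree $d$ are multiples of $2^{-d}$, so its weight at level $d$ is at least $4^{-d}$. Hence, for an absolute constant $C$,
$$\Pr[\deg g_\rho=d]\le(Cp\sqrt S)^d.\tag{4}$$

Let $\theta>0$ be a sufficiently small constant, and put $p_0=\theta/\sqrt S$. By (4) and (D), the number of relevant variables after $\mathcal R_{p_0}$ has bounded third moment. For $p\le p_0$, apply a further restriction from $\mathcal R_{p/p_0}$ and take a union bound over $j$-sets of these variables. This proves part 1 for $p\le p_0$. For $p>p_0$, part 1 is trivial.

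If a $\pm1$-valued function $u$ has degree $d$, then $2^du$ is an integer combination of characters. By Parseval's identity, the absolute values of the coefficients sum to at most $4^d$. So $u$ is a majority of at most $4^d$ possibly negated parities. Since majority has polynomial-size formulas, $L_\oplus(u)\le2^{O(d)}$. Summing (4) over $d\ge2$ proves part 2 for $p\le p_0$.

If $p_0<p\le\theta$, apply Lemma 9(2) with $t=\theta^2/p^2$. It gives $O(p^2S)$ functions, each with $\mathbb E L_\oplus^2=O(1)$ after restriction. Minkowski's inequality gives the bound $O(p^4S^2)$. If $p>\theta$, use $L_\oplus(g_\rho)\le S$. ∎

## 6. Proof of Theorem 3

Fix a formula $F$ of size $S$ for $f$. Let $K$ be the largest power of two with $K^{112}\le\log S$. For a parameter $t\in[S^{1/8},S^{1/4}]$, put
$$t_-=t/K^{103},\qquad t_0=t/K^{13},\qquad t_+=2^{K^2}t,\qquad p=\sqrt{K^3/t},\qquad W=p^2S.$$
Thus
$$p^2t_-=K^{-100},\qquad p^2t_0=K^{-10},\qquad p^2t=K^3,\qquad S/t=W/K^3.$$
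For large $S$ we have $t_-\ge1$, $t_+<S$ and $pK^{15}\le1$.

### Step 1. Choosing the scale

We choose $t$ so that
$$\sum_{v:\ t_0<|v|\le t_+}\varepsilon_v=O(S/K^{110})\tag{5}$$
and
$$\sum_{h:\ t_0<|h|\le t,\ |\mathrm{parent}(h)|>t_+}|h|=O(S/K).\tag{6}$$
To see that this is possible, take $\log t$ uniform in $[\frac18\log S,\frac14\log S]$.

The slacks are nonnegative and sum to $2S-\Phi(f)\le2S$. A given gate appears in (5) with probability $O(K^2/\log S)=O(K^{-110})$.

A subformula appearing in (6) has a parent more than $2^{K^2}$ times its size. Each leaf lies in at most $(\log S)/K^2$ subformulas with this property. Each of them has size in $(t_0,t]$ with probability $O(\log K/\log S)$. So the expected sum in (6) is $O(S\log K/K^2)$.

By Markov's inequality, some $t$ satisfies both (5) and (6). Fix it, and let $\rho\sim\mathcal R_p$.

### Step 2. Few pieces fail to become tame

Let $B$ be the number of $t$-pieces $h$ for which $h_\rho$ is not tame. We show that
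$$\mathbb EB=O(W/K^5).\tag{7}$$

Decompose each $t$-piece of size greater than $t_0$ at scale $t_0$. A smaller $t$-piece is itself a $t_0$-piece. Altogether there are $O(S/t_0)=O(WK^{10})$ chains.

Call a side input *tiny* if its size is at most $t_-$. Call a gate with size in $(t_0,t]$ *principal* unless it is a chain gate with a tiny side input. Side inputs are disjoint, so there are $O(S/t_-)=O(WK^{100})$ principal gates.

We count three kinds of failure after restriction.

*(a) A $t_0$-piece depends on at least three variables.* By Lemma 10(1), the expected number is $O(W\sqrt{p^2t_0})=O(W/K^5)$.

*(b) In some chain, the position of the topmost firing tiny side input is not constant.* Here "none" counts as a position. Put $q=K^{-15}$, and generate $\rho$ by applying $\mathcal R_{p/q}$ and then $\mathcal R_q$. After the first stage, the expected number of tiny inputs depending on at least three variables is
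$$O\big(q^{-3}W\sqrt{p^2t_-}\big)=O(W/K^5).$$
If a chain has no such input, then by (E) with $k=2$ and $d=1$, it fails with probability at most $18q$. The expected number of failing chains is thus $O(W/K^5+qWK^{10})=O(W/K^5)$.

*(c) A principal gate has tame inputs but is not clean.* By Corollary 8(3) and Lemma 5, this happens at $v$ with probability at most
$$c_0^{-1}(pJ_v+p^2P_v)\le c_0^{-1}\big(\sqrt{p^2\varepsilon_v}+p^2\varepsilon_v\big).$$
By (5) and Cauchy–Schwarz, the expected number of these failures is
$$O\big(\sqrt{WK^{100}\cdot WK^{-110}}+WK^{-110}\big)=O(W/K^5).$$

It remains to check that a $t$-piece containing no failure becomes tame. We argue upward from its $t_0$-pieces, which are tame because (a) does not occur. A principal gate with tame inputs is clean, and so has a tame output by Lemma 6.

Consider a chain whose bottom input is tame. The position in (b) is constant. If it is "none", each gate with a tiny side input copies its other input, so tameness passes to the top of the chain. Otherwise the gate at that position is constant, hence tame, and the same argument applies above it. This proves (7).

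### Step 3. Pieces with small measure contribute little

The number of $t$-pieces can be much larger than $S/t$, because $F$ may have long chains above scale $t$. This step shows that such chains would create too much slack.

Let $\mathcal V$ be the set of $t_+$-pieces of size greater than $t$. Let $\mathcal P$ be the set of $t$-pieces inside them, that is, those whose parent has size at most $t_+$. Put $\phi_h=\Phi^\circ(h_\rho)$. By (2) and Lemma 5, $\mathbb E\sum_{\mathcal P}\phi_h\le2W$.

The difference $\sum_{\mathcal P}\Phi(h)-\sum_{\mathcal V}\Phi(v)$ is the total slack of the gates with size in $(t,t_+]$. So (2) and (5) give
$$\mathbb E\sum_{v\in\mathcal V}\Phi(v_\rho)\ge\mathbb E\sum_{h\in\mathcal P}\phi_h-O(W/K).\tag{8}$$

For $\mu\in[K,K^2]$, define
$$U(\mu)=\mathbb E\sum_{h\in\mathcal P}\min(\phi_h,\mu),\qquad T(\mu)=\mathbb E\,\#\{h\in\mathcal P:\phi_h>\mu\}.$$
Mark $h\in\mathcal P$ if $\phi_h>\mu$ or $h_\rho$ is not tame. The number $N$ of marked pieces satisfies $\mathbb EN\le T(\mu)+\mathbb EB$.

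By Corollary 8(2), each unmarked $h_\rho$ depends on $O(\sqrt\mu)$ variables. Apply Lemma 9(1) to each $v\in\mathcal V$. By (3), every restricted block has $\Phi=O(\mu)$. By (1), every marked piece has $\Phi(h_\rho)\le\phi_h+\phi_h/\mu+\mu+2$. Subadditivity gives
$$\sum_{v\in\mathcal V}\Phi(v_\rho)\le\Big(1+\frac1\mu\Big)\sum_{h\text{ marked}}\phi_h+O\big(\mu(N+W/K^3)\big).$$
Take expectations and compare with (8). We obtain
$$\mathbb E\sum_{h\text{ unmarked}}\phi_h=O(\mu\,\mathbb EN+W/K).$$
Marked pieces contribute at most $\mu\,\mathbb EN$ to $U(\mu)$. Using (7), we conclude that for an absolute constant $A\ge1$,
$$U(\mu)\le A\big(\mu T(\mu)+W/K\big).$$

On the other hand, $U(\mu)-U(\mu/2)\ge\mu T(\mu)/2$ by definition. As in the hole-filling argument of analysis, the two inequalities combine to give
$$U(\mu/2)-\frac{AW}K\le\Big(1-\frac1{2A}\Big)\Big(U(\mu)-\frac{AW}K\Big).$$
Apply this for $\mu=K^2,K^2/2,\dots,2K$, starting from $U(K^2)\le2W$. With $\eta=-\log(1-\frac1{2A})\in(0,1]$, we get
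$$U(K)=O(WK^{-\eta}).\tag{9}$$

### Step 4. Building the formula with parity leaves

Call a $t$-piece $h$ *wide* if $h_\rho$ depends on at least $k_0$ variables. We bound the expected number of wide pieces in four groups.

* Non-tame pieces contribute $O(W/K^5)$, by (7).
* Tame wide pieces in $\mathcal P$ have $\phi_h\ge c_0$, so they contribute $O(U(K))$.
* Pieces outside $\mathcal P$ of size at most $t_0$ contribute $O(W/K^5)$, by Step 2(a).
* The other pieces outside $\mathcal P$ contribute $O(W/K)$, by (6) and Lemma 10(1) with $j=2$.

By (9), the expected number of wide pieces is $O(WK^{-\eta})$.

Each tame piece has $L_\oplus=O(1)$. A non-tame function has degree at least two, so Lemma 10(2), (7) and Cauchy–Schwarz give
$$\mathbb E\sum_{h:\ h_\rho\text{ not tame}}L_\oplus(h_\rho)
=O\Big(\sqrt{\mathbb EB\cdot\textstyle\sum_h(p^2|h|+p^4|h|^2)}\Big)
=O\big(\sqrt{WK^{-5}\cdot WK^3}\big)=O(W/K).$$

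Now apply Lemma 9(1) to all of $F$, marking the wide pieces. Their expected total $L_\oplus$ is $O(WK^{-\eta})$. The expected number of blocks is also $O(WK^{-\eta})$, and every restricted block is a $k_0$-list.

Apply one more independent restriction, from $\mathcal R_{1/(36k_0)}$. This does not increase $L_\oplus$ of any marked piece. By (3), it leaves each block with expected size $O(1)$. The combined restriction has parameter $p'=p/(36k_0)$, and $p'\ge S^{-1/8}$ for large $S$. Therefore
$$\mathbb E_{\rho'\sim\mathcal R_{p'}}L_\oplus(f_{\rho'})=O(p'^2SK^{-\eta}).$$
This proves Theorem 3 with $\lambda=\eta/112$. ∎

## 7. Proof of Theorem 1

Call a symmetric function *$r$-central* if it has $2r$ variables and takes different values at weights $r-1$ and $r+1$.

The polynomial method gives lower bounds against parity leaves at the cost of powers of $\log r$ [Tal2, KKLMO]. We cannot afford that loss. We reduce it by a two-level construction, similar to the one Høyer and de Wolf [HW] used for disjointness. The second half of the proof removes high-degree characters by a random restriction, in the spirit of Krause and Pudlák [KP].

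**Lemma 11.** Every $r$-central function $f$ has $L_\oplus(f)=\Omega\big(r^2/(\log\log r)^2\big)$.

*Proof.* Write $\|R\|$ for the sum of the absolute values of the Fourier coefficients of $R$. This norm is submultiplicative. Let $f$ have a formula with $S$ parity leaves. By padding, assume $S$ exceeds a suitable constant.

*An approximation of small norm.* Put $t=\log^2S$. By Lemma 9(2), $f=G(g_1,\dots,g_N)$, where $G$ is a formula of size $N=O(S/t)$ and each $g_j$ has at most $t$ parity leaves.

Apply (A) to $g_j$, treating its leaves as independent variables. The resulting polynomial has $t^{O(\sqrt t)}$ Fourier coefficients, each of absolute value at most one. Substituting the parities gives a function $R_j$ with $|R_j-g_j|\le1/3$ and $\|R_j\|\le t^{O(\sqrt t)}$.

By (A) and (B), there is a polynomial $Q$ of degree $D=O(\sqrt N)$ such that $|Q(y+e)-G(y)|\le1/10$ for all Boolean $y$ and all $e\in[-1/3,1/3]^N$. In particular, $|Q|\le2$ on $[-1/3,1/3]^N$. By Markov's inequality for polynomials, each partial derivative increases the supremum on this box by a factor of at most $3D^2$. Each of the at most $(N+1)^D$ coefficients of $Q$ therefore has absolute value at most $2(3D^2)^D$.

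Thus $R=Q(R_1,\dots,R_N)$ satisfies $|R-f|\le1/10$ and
$$\log\|R\|=O\big(\sqrt{S/t}\,(\log S+\sqrt t\log t)\big)=O(\sqrt S\log\log S).\tag{10}$$

*The norm must be large.* Group the variables into $r$ pairs. For $\Gamma\subseteq[r]$ and $u\in\{0,1\}^\Gamma$, set both variables of each pair $j\in\Gamma$ to $u_j$. Set each other pair independently to $01$ or $10$ at random. Let $R_\Gamma(u)$ be the expected value of $R$.

Then $R_\Gamma(u)$ is within $1/10$ of the value of $f$ at weight $r-|\Gamma|+2|u|$. If $|\Gamma|$ is odd, this symmetric function of $u$ differs at its two middle weights.

Say that a character *splits* a pair if it contains exactly one variable of the pair. A character that splits a pair outside $\Gamma$ averages to zero. Any other character becomes, up to sign, a character whose degree is the number of pairs it splits.

Choose $\Gamma$ uniformly at random, and put $d=\lceil\log(50\|R\|)\rceil$. The part of $R_\Gamma$ of degree above $d$ has expected norm at most $2^{-d}\|R\|\le1/50$. So its norm is at most $1/10$ with probability at least $4/5$. Also, $|\Gamma|$ is odd and at least $r/3$ with probability $1/2-o(1)$.

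Fix a $\Gamma$ with both properties. Truncating $R_\Gamma$ to degree $d$ gives an approximation with error at most $1/5$. By (C), $d=\Omega(r)$. Together with (10), this proves the lemma. ∎

**Proof of Theorem 1.** Fix $w-m$ variables to one and $n-w-m$ variables to zero. We may thus assume that $f$ is $m$-central. Let $S=L(f)$. Since $f$ depends on all its variables, $S\ge2m$. We may assume $S\le m^3$.

Take $p$ from Theorem 3, so that $p\ge m^{-3/8}$. The number of variables that $\mathcal R_p$ sets to one has mean $(1-p)m$ and variance at most $m$. The same holds for zero. By Chebyshev's inequality, with probability $1-o(1)$ both numbers are at most $(1-p/2)m$.

In that event, fix further variables until both numbers equal $\lfloor(1-p/2)m\rfloor$. The result is $r$-central with $pm/2\le r\le m$. Lemma 11 and Theorem 3 now give
$$\Omega\!\left(\frac{p^2m^2}{(\log\log m)^2}\right)\le\mathbb E\,L_\oplus(f_\rho)\le O\!\left(\frac{p^2S}{\log^\lambda m}\right).$$
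Hence $S=\Omega(m^2\log^cm)$ with $c=\lambda/2$. For majority, take $w=\lfloor n/2\rfloor$. ∎

**Remark.** The general statement of Theorem 1 is optimal up to the value of $c$. The function $\bigoplus_{i<j}x_ix_j$ satisfies its hypothesis. Recursive halving writes this function as an XOR of products of two parities, with formula sizes $S_i$ satisfying $\sum_i\sqrt{S_i}=O(n\log n)$. Place term $i$ at depth at most $\lceil\log(\sum_j\sqrt{S_j}/\sqrt{S_i})\rceil$ in an XOR tree, as Kraft's inequality allows. Each XOR gate doubles the sizes of its inputs, so the resulting De Morgan formula has size $O(n^2\log^2n)$.
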